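\documentclass[12pt]{amsart}
\usepackage{amssymb,a4wide,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\Wh}{Wh}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\mob}{mob}
\DeclareMathOperator{\sgn}{sgn}
\renewcommand{\subset}{\subseteq}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\ob}{\overline{\mathfrak{b}}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\sh}{\mathsf{h}}
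\newcommand{\se}{\mathsf{e}}
\newcommand{\sv}{\mathsf{v}}
\newcommand{\bc}{\mathbf{c}}
\newcommand{\bd}{\mathbf{d}}
\newcommand{\bK}{\mathbf{K}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\tL}{\tilde{L}}
\newcommand{\tlt}{\tilde{t}}

\begin{document}

\title[LCE for general linear groups]{On local character expansions for all irreducible representations of general linear groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We compute the full local character expansion of every irreducible representation of a general linear group over an arbitrary non-archimedean local field. As in Gurevich's work on principal blocks, one formula involves dimensions of degenerate Whittaker models, and another involves Kazhdan-Lusztig polynomials. The new ingredient is an explicit endomorphism of the ring of symmetric functions attached to an endo-class, tame or wild. We also show, in every residual characteristic, that the expansion holds on the domain conjectured by Hales, Moy and Prasad.
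\end{abstract}

\maketitle

\section{Introduction}

The Zelevinsky theory describes the irreducible representations of $p$-adic general linear groups by combinatorics that is the same for all supercuspidal supports. The behavior of a character near the identity, on the other hand, is sensitive to the arithmetic of the supercuspidal support. In this paper we separate these two contributions to the local character expansion, and compute both.

Let $F$ be a non-archimedean local field of any characteristic, with residue field of size $q$ and characteristic $p$. Let $G_n=GL_n(F)$. All representations are smooth and complex. For $\lambda$ in the set $P(n)$ of partitions of $n$, let $P_\lambda=M_\lambda N_\lambda$ be the standard parabolic subgroup, $\mathbf r_\lambda$ its Jacquet functor, $I_\lambda=C^\infty(P_\lambda\backslash G_n)$ the degenerate principal series, and $\mathcal O_\lambda$ the nilpotent orbit of Jordan type $\lambda$.

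The character of a finite-length $G_n$-representation $\pi$ has a Harish-Chandra--Howe expansion \cite{Howe,HC}
\begin{equation}\label{eq:lce}
\tr\pi(1+X)=\sum_{\mu\in P(n)}c_\mu(\pi)\,\widehat\mu_{\mathcal O_\mu}(X)
\end{equation}
for $X$ near $0$. We normalize $\widehat\mu_{\mathcal O_\mu}(X)$ to be $\tr I_{\mu^t}(1+X)$ for topologically nilpotent $X$. Thus \eqref{eq:lce} says that $\pi$ and $\sum_\mu c_\mu(\pi)I_{\mu^t}$ agree on a small open subgroup. In this form it holds for all $F$ \cite[Theorem 1.3]{HV}.

Let $d_\alpha(\pi)=\dim\Wh(\mathbf r_\alpha(\pi))$, where $\Wh$ is the Whittaker functor. For irreducible $\pi$ whose supercuspidal support consists of characters of $F^\times$, Gurevich \cite{G24}, extending \cite{G22}, proved that
\begin{equation}\label{eq:gur}
d_\alpha(\pi)=\sum_{\mu\in P(n)}s(\alpha,\mu^t)\,c_\mu(\pi)\qquad\text{for all }\alpha\in P(n).
\end{equation}
Here $s(\alpha,\lambda)$ counts the $\{0,1\}$-matrices with row sums $\alpha$ and column sums $\lambda$. Our first goal is a formula that contains \eqref{eq:gur} and applies to every irreducible representation.

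Let $\Lambda=\bigoplus\Lambda_m$ be the ring of symmetric functions over $\R$, with its usual elements $\sh_k,\se_k,\mathsf p_k,\mathsf m_\alpha$ and its involution $\omega$ \cite{Mac}. We set
\[
\bc(\pi)=\sum_{\mu\in P(n)}c_\mu(\pi)\,\sh_{\mu^t},\qquad
\bd_\delta(\pi)=\sum_{\alpha\in P(n/\delta)}d_{\delta\alpha}(\pi)\,\omega(\mathsf m_\alpha)\quad(\delta\mid n).
\]
We have $\bc(\pi_1\times\pi_2)=\bc(\pi_1)\bc(\pi_2)$, where $\times$ is parabolic induction \cite[Theorem 1.5]{HV}. Since $\se_\lambda=\sum_\alpha s(\alpha,\lambda)\mathsf m_\alpha$, the formula \eqref{eq:gur} reads $\bc(\pi)=\bd_1(\pi)$.

We need two families of ring endomorphisms of $\Lambda$. The first is $\Psi_f:\mathsf p_k\mapsto\mathsf p_{fk}$, which raises each variable to the power $f$. For the second, let $Q>1$ and let $r\geq0$ be a rational number with exact denominator $e$. Define $\sv_k\in\Lambda_k$ recursively by
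\begin{equation}\label{eq:newton}
\sum_{k=1}^mQ^{-(m-k)\lfloor kr\rfloor}\,\sv_k\,\sh_{m-k}=(Q^m-1)\,\sh_m\qquad(m\geq1),
\end{equation}
and define $\varphi_{r,Q}$ on generators by
\begin{equation}\label{eq:phi}
\varphi_{r,Q}(\se_j)=(-1)^{k-j}\,Q^{k(kr-1)/2}\,\sv_k,\qquad k=je.
\end{equation}
Modulo products of terms of lower degree, $\sv_k$ is a non-zero multiple of $\sh_k$. Hence $\varphi_{r,Q}$ is an automorphism when $r$ is an integer.

An irreducible supercuspidal representation has an \emph{endo-class} $\Theta$ \cite{BK93,BH}, represented by a simple character attached to a field $F[\beta]$. The degree of $\Theta$ is $[F[\beta]:F]$. It equals $1$ exactly for the twists of depth-zero representations by characters. Choose a defining sequence $\beta=\beta_0,\beta_1,\ldots,\beta_s$ of successive approximations \cite[(2.4.2)]{BK93}, appending $0$ if necessary, so that $\beta_s$ is its only term in $F$. Let $e_i$ and $f_i$ be the ramification index and residual degree of $F[\beta_i]/F$. Let $0<r_1<\ldots<r_s$ be the jumps: $-r_i$ is the critical exponent $k_0$ of $\beta_{i-1}$, measured with the valuation of $F$. Then $e_{i-1}r_i\in\Z$ and $f_i\mid f_{i-1}$, and we put
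\[
\Phi_\Theta=T_s\circ\cdots\circ T_1,\qquad
T_i=\varphi_{e_ir_i,\,q^{f_i}}\circ\Psi_{f_{i-1}/f_i}\circ\bigl(\varphi_{e_{i-1}r_i,\,q^{f_{i-1}}}\bigr)^{-1}.
\]

Call a representation \emph{$\Theta$-pure} if its supercuspidal support consists of representations of endo-class $\Theta$. By \cite{Zel}, every irreducible representation is a product of irreducible pure representations.

\begin{theorem}\label{thm:main}
Let $\pi$ be any irreducible representation of $G_n$. Write $\pi=\pi_1\times\cdots\times\pi_l$, with $\pi_j$ irreducible and $\Theta_j$-pure. Then
\[
\bc(\pi)=\prod_{j=1}^l\Phi_{\Theta_j}\bigl(\bd_{\deg\Theta_j}(\pi_j)\bigr).
\]
\end{theorem}

In particular, wild ramification affects the expansion only through the numbers $e_i,f_i,r_i$. When $\deg\Theta=1$, the map $\Phi_\Theta$ is the identity. This gives the exact range of \eqref{eq:gur}.

\begin{corollary}\label{cor:sharp}
An irreducible representation satisfies \eqref{eq:gur} if and only if every member of its supercuspidal support is a twist of a depth-zero representation by a character.
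\end{corollary}

\subsection{Kazhdan-Lusztig theory}
Our second formula takes Zelevinsky parameters as its input. Let $\rho$ be an irreducible supercuspidal representation of $G_{u\deg\Theta}$ of endo-class $\Theta$, and set
\[
\Phi_\rho=\Phi_\Theta\circ\omega\circ\Psi_u\circ\omega.
\]
Write $\nu=|\det|_F$ and $[a,b)=\{\nu^a\rho,\ldots,\nu^{b-1}\rho\}$. A multisegment on the line of $\rho$ has the form $\m=\sum_{i=1}^k[a_i,b_{w(i)})$, for integers $a_1\geq\ldots\geq a_k$ and $b_1\geq\ldots\geq b_k$, and a permutation $w\in S_k$ that we take to be the longest possible. Let $Z_\rho(\m)$ be the irreducible representation attached to $\m$ in \cite{Zel}.

\begin{theorem}\label{thm:kl}
Let $w_0\in S_k$ be the longest element, and let $P_{\cdot,\cdot}$ denote Kazhdan-Lusztig polynomials. With the convention $\sh_j=0$ for $j<0$, we have
\[
\bc(Z_\rho(\m))=\sum_{\sigma\in S_k}\sgn(\sigma w)\,P_{w_0\sigma,\,w_0w}(1)\prod_{i=1}^k\Phi_\rho\bigl(\sh_{b_{\sigma(i)}-a_i}\bigr).
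\]
\end{theorem}

Every irreducible representation is a product of representations of the form $Z_\rho(\m)$, so this determines all local character expansions. For the trivial character $\rho$ of $F^\times$ it is the second theorem of \cite{G24}.

\subsection{Range of validity}
Hales, Moy and Prasad conjectured \cite{MP} that the depth of $\pi$ controls the neighborhood on which \eqref{eq:lce} holds. Waldspurger \cite{W95} and DeBacker \cite{DeB} proved this for large $p$. For $G_n$ with $n\geq4$ and $p\leq 2n$, it is recorded as open in \cite[Remark 2.13]{ABN}.

\begin{theorem}\label{thm:hmp}
For every $F$ and every irreducible $G_n$-representation $\pi$ of depth $\varrho$, the expansion \eqref{eq:lce} holds on all Moy-Prasad subgroups of level $\varrho+$.
\end{theorem}

\subsection{Earlier work}
For large $p$, Murnaghan \cite{Mur} identified the expansion of a supercuspidal $G_n$-representation with Shalika germs of an elliptic element. Descent formulas for characters in tame situations appear in \cite{KM,Spice}. Shalika germs of tamely ramified elements of $G_n$ are computed by a recursion of Waldspurger \cite{W89,W91}, which Kivinen and Tsai \cite{KT} recast as an iteration of ``slope plethysms'' of $\Lambda$. The shape of $\Phi_\Theta$ is modelled on their formula, although we do not use their results. They point out that the recursion breaks down for wild extensions. For arbitrary $p$, the case $n=2$ and the leading terms for all $n$ are treated in \cite{HV}, the latter following \cite{MW}.

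Our proof follows the multiplicities in $\pi$ of truncated simple characters, as the level of truncation grows from $0$ to $\infty$. Between two jumps these multiplicities behave like those of a virtual degenerate principal series of a general linear group over $F[\beta_i]$, and so are encoded by one symmetric function. It starts as $\bd_{\deg\Theta}(\pi)$, changes by $T_i$ at the jump $r_i$, and ends as $\bc(\pi)$. The comparison of multiplicities at nearby points of the building, on which this rests, comes from \cite{W95,BM,DeB}; see also \cite{Tsai}.

\section{Degenerate principal series}\label{sect:dps}

In this section and the next, $E$ is a non-archimedean local field with residue field $k_E$ of size $Q$, $V$ is an $E$-vector space of dimension $m$, and $B=\End_E(V)$.

A basis $v_1,\ldots,v_m$ of $V$ with real \emph{degrees} $a_1,\ldots,a_m$ defines a \emph{lattice function} $L(a)=\bigoplus_j\mathfrak p_E^{\lceil a-a_j\rceil}v_j$, $a\in\R$. We say that the basis \emph{splits} $L$. Put
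\[
\fb_{L,t}=\{b\in B: bL(a)\subset L(a+t)\text{ for all }a\},\qquad U_{L,t}=1+\fb_{L,t}\quad(t>0).
\]
An index $t+$ stands for $t+\varepsilon$ with small $\varepsilon>0$, and $-t+$ stands for $-t+\varepsilon$.

The sum $\gr L=\bigoplus_aL(a)/L(a+)$ is a free graded module over the graded field $\gr E=k_E[\varpi^{\pm1}]$. Its endomorphisms of degree $t$ form the space $\ob_{L,t}=\fb_{L,t}/\fb_{L,t+}$. The \emph{type} of $L$ is the function $x(a)=\dim_{k_E}L(a)/L(a+)$ on $\R/\Z$. It determines $L$ up to the action of $B^\times$. We write
\[
|x|=\sum_ax(a),\qquad x\cdot x=\sum_ax(a)^2,\qquad (k)_Q=\prod_{j=1}^k(Q^j-1),\qquad (x)_Q=\prod_a(x(a))_Q.
\]

For $t\geq0$, define $N_g(x,t)$ linearly in $g\in\Lambda_m$, by letting $N_{\sh_\lambda}(x,t)$ be the dimension of the space of $U_{L,t+}$-fixed vectors in the representation $I_\lambda$ of $B^\times$.

Fix a rational $r\geq0$ with exact denominator $e$. Consider the algebra of formal sums of symbols $y^x$, indexed by types, with product
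\[
y^xy^{x'}=Q^{\langle x,x'\rangle-r|x||x'|}\,y^{x+x'},\qquad
\langle x,x'\rangle=\sum_{a\in\R/\Z}\ \sum_{0<s\leq r}x(a)\,x'(a+s).
\]
If $x'$ is $e^{-1}$-periodic, then $\langle x,x'\rangle=r|x||x'|$. For $a\in\R/e^{-1}\Z$, let $\bar y_a=y^x$, where $x$ is the indicator function of $a+e^{-1}\Z$. The $\bar y_a$ are therefore independent commuting variables. For $g\in\Lambda_m$, put
\[
\cN_{r,Q}(g)=Q^{(m-rm^2)/2}\sum_{|x|=m}\frac{N_g(x,r)}{(x)_Q}\,y^x .
\]

\begin{proposition}\label{prop:slope}
The map $\cN_{r,Q}$ is a ring homomorphism, and $\cN_{r,Q}(\varphi_{r,Q}(g))=g(\bar y)$ for all $g\in\Lambda$.
\end{proposition}

\begin{proof}
Every flag in $V$ is adapted to some basis that splits $L$. Hence the $U_{L,0+}$-orbits of flags of type $\lambda$ correspond to graded flags in $\gr L$ whose successive quotients have types $x^i$ with $|x^i|=\lambda_i$. For given $x^i$ there are $(x)_Q/\prod_i(x^i)_Q$ such graded flags. The $U_{L,0+}$-orbit of a flag with stabilizer $P$ consists of
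\[
[U_{L,0+}:(U_{L,0+}\cap P)U_{L,r+}]=Q^{\sum_{i<j}\langle x^i,x^j\rangle}
\]
orbits of $U_{L,r+}$. This says that $\cN_{r,Q}(\sh_\lambda)=\prod_i\cN_{r,Q}(\sh_{\lambda_i})$.

For the second claim, we may discard all types that are not supported on a fixed finite $e^{-1}\Z$-stable subset of $\R/\Z$, since doing so is a ring homomorphism. Let $\ell$ be the size of this subset, and number its preimage in $\R$ increasingly by $\Z$. Translation by $1$ becomes $a\mapsto a+\ell$, and translation by $r$ becomes $a\mapsto a+R$, where $R=r\ell$.

Given a type $x$ with $|x|=m$, put $z_a=(Q^{x(a)}-1)\,Q^{x(a+1)+\ldots+x(a+R)}$. On the $\ell$-dimensional space of sequences with $u_{a+\ell}=Q^{-m}u_a$, consider the operator
\[
(u_a)\longmapsto(u_a-u_{a-1}+z_au_{a+R}),
\]
which is a form of the Lax operator of the Bogoyavlensky lattice. It kills the sequences with $u_{a-1}=Q^{x(a)}u_a$, so its determinant is zero.

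Expand the determinant multilinearly in the rows. A term chooses one of the steps $0,-1,R$ for each $a\in\Z/\ell\Z$, so that the steps define a permutation of $\Z/\ell\Z$. Suppose that the step $R$ is chosen on a set $\epsilon$ of size $k$, and that the step $-1$ is chosen $i$ times. Then $kR-i=w\ell$ for an integer $w$, and the term equals $\pm Q^{-mw}\prod_{a\in\epsilon}z_a$. The two terms with $k=0$ add up to $1-Q^m$. If $k>0$, then $0\leq i<\ell$, which forces $w=\lfloor kr\rfloor$. Thus
\begin{equation}\label{eq:det}
\sum_{\epsilon\neq\emptyset}\kappa(\epsilon)\,Q^{-m\lfloor|\epsilon|r\rfloor}\prod_{a\in\epsilon}z_a=Q^m-1,
\end{equation}
with integers $\kappa(\epsilon)$ that do not depend on $x$ or $m$. When $k=je$ we have $i=0$. In that case $\kappa(\epsilon)=(-1)^{k-j}$ if $\epsilon$ is a union of $j$ cosets of $e^{-1}\Z$, and $\kappa(\epsilon)=0$ otherwise.

Identify $\epsilon$ with its indicator function, and put
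\[
Y_k=Q^{(k-rk^2)/2-k\lfloor kr\rfloor}\sum_{|\epsilon|=k}\kappa(\epsilon)\,Q^{\langle\epsilon,\epsilon\rangle}\,y^\epsilon .
\]
The coefficient of $y^x$ in $Y_k\,\cN_{r,Q}(\sh_{m-k})$, divided by its coefficient in $\cN_{r,Q}(\sh_m)$, is $Q^{-k\lfloor kr\rfloor}\sum_{|\epsilon|=k}\kappa(\epsilon)\prod_{a\in\epsilon}z_a$. So \eqref{eq:det} says that the $Y_k$ satisfy the image of the recursion \eqref{eq:newton}, and $Y_k=\cN_{r,Q}(\sv_k)$. For $k=je$ we have $Y_k=(-1)^{k-j}Q^{(k-rk^2)/2}\se_j(\bar y)$. Comparison with \eqref{eq:phi} ends the proof.
\end{proof}

\section{Multiplicity systems}\label{sect:sys}

We say that $(\tL,\tlt)$ is \emph{near} $(L,t)$ if it arises from a sufficiently small change of $t$ and of the degrees of a basis that splits $L$. In that case
\begin{equation}\label{eq:near}
\fb_{L,t+}\subset\fb_{\tL,\tlt+}\subset\fb_{\tL,\tlt}\subset\fb_{L,t},
\end{equation}
and the same holds with $-t,-\tlt$ in place of $t,\tlt$.

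A \emph{multiplicity system} on an open interval $I\subset(0,\infty)$ is a $B^\times$-invariant family of functions $\xi_{L,t}:\ob_{L,-t}\to\R$, $t\in I$, such that
\begin{equation}\label{eq:sys}
\xi_{\tL,\tlt}(\tilde b)=\sum_{b\subset\tilde b}\xi_{L,t}(b)\qquad\text{for }(\tL,\tlt)\text{ near }(L,t).
\end{equation}
Here $b$ and $\tilde b$ are viewed as cosets in $B$. By invariance, $\xi_{L,t}(b)$ depends only on $t$ and the isomorphism class of the pair $(\gr L,b)$. The system is \emph{nilpotent} if it is supported on nilpotent endomorphisms. For $L$ of type $x$, put $N_\xi(x,t)=\sum_b\xi_{L,t}(b)$. Taking $\tL=L$ in \eqref{eq:sys}, we get for small $\varepsilon>0$
\begin{equation}\label{eq:sides}
N_\xi(x,t+\varepsilon)=N_\xi(x,t),\qquad N_\xi(x,t-\varepsilon)=\xi_{L,t}(0).
\end{equation}

Fix a character $\psi_E$ of $E$ that is trivial on $\mathfrak p_E$ and not on $\mathfrak o_E$. The lattice dual to $\fb_{L,t}$ is $\fb_{L,-t+}$. So the characters of $U_{L,t}/U_{L,t+}$ are $\psi_b(1+X)=\psi_E(\tr bX)$, for $b\in\ob_{L,-t}$. The multiplicities of the $\psi_b$ in an admissible $B^\times$-representation form a system on $(0,\infty)$. For $I_\lambda$ this system is nilpotent: if $\psi_b$ is trivial on $U_{L,t}\cap P$ for a parabolic subgroup $P$, then the coset $b$ meets the nilradical of its Lie algebra. Sending $\sh_\lambda$ to this system, we attach linearly to each $g\in\Lambda_m$ a nilpotent system $\xi^g$, with $N_{\xi^g}=N_g$.

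A nilpotent $b\in\ob_{L,-t}$ has a homogeneous Jordan basis, which lifts to a basis that splits $L$. Its isomorphism class is determined by the ranks of its powers on the graded pieces of $\gr L$. We put $\|b\|=\sum_{k\geq1}\rk b^k$.

\begin{lemma}\label{lem:rigid}
A nilpotent system on $I$ that vanishes at one level $t\in I$ is zero. Every nilpotent system on $I$ is the restriction of $\xi^g$, for a unique $g\in\Lambda_m$.
\end{lemma}

\begin{proof}
For $\lambda\in P(m)$, choose a nilpotent $X_\lambda\in B$ with a Jordan basis $v_{ij}$, $1\leq j\leq\lambda_i$, so that $X_\lambda v_{ij}=v_{i,j+1}$. Given $t\in I$ and real numbers $a=(a_i)$, let $L$ be the lattice function in which $v_{ij}$ has degree $a_i-jt$, and put $F_\lambda(a,t)=\xi_{L,t}(X_\lambda)$. The functions $F_\lambda$ determine the nilpotent system $\xi$.

Suppose that $F_\mu=0$ whenever $\|X_\mu\|>\|X_\lambda\|$. For $(\tilde a,\tlt)$ close to $(a,t)$, the change of degrees defines a second grading of $\gr L$, for which $X_\lambda$ is homogeneous. By \eqref{eq:sys}, $F_\lambda(\tilde a,\tlt)$ is the sum of $\xi_{L,t}(b)$ over all $b$ that equal $X_\lambda$ plus terms of higher second degree. On each piece $L(c)/L(c+)$, the rank of $b^k$ is at least the rank of its leading term $X_\lambda^k$. So a nilpotent $b$ in this sum is either isomorphic to $X_\lambda$ or satisfies $\|b\|>\|X_\lambda\|$. Hence $F_\lambda(\tilde a,\tlt)$ is a positive multiple of $F_\lambda(a,t)$. The zero set of $F_\lambda$ is thus open and closed, and $F_\lambda$ vanishes identically if it vanishes at one point.

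By descending induction on $\|X_\lambda\|$, the system is determined by the numbers $F_\lambda(0,t)$, $\lambda\in P(m)$, for any one $t\in I$. This proves the first claim, and shows that nilpotent systems on $I$ form a space of dimension at most $\dim\Lambda_m$.

If $\xi^g$ vanishes on $I$, it vanishes on $(0,\infty)$. Then $N_g(x,0)=N_g(x,\varepsilon)=0$ for all $x$. Since $\varphi_{0,Q}$ is bijective, Proposition \ref{prop:slope} shows that $\cN_{0,Q}$ is injective, so $g=0$. The second claim follows by counting dimensions.
\end{proof}

Let $\mob(b)$ be the value of the M\"obius function on the lattice of $b$-stable graded submodules of $\gr L$. It is zero unless the pair $(\gr L,b)$ is semisimple. If the pair is a sum of $k_i$ copies of pairwise distinct simple objects, whose endomorphism fields have $Q_i$ elements, then
\begin{equation}\label{eq:mob}
\mob(b)=\prod_i(-1)^{k_i}Q_i^{k_i(k_i-1)/2}.
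\end{equation}
Put $S_\xi(x,t)=\sum_b\mob(b)\,\xi_{L,t}(b)$.

\begin{lemma}\label{lem:mob}
Every multiplicity system satisfies
\[
\frac{S_\xi(x,t)}{(x)_Q}=\sum(-1)^l\,\frac{N_\xi(\tilde x,t)}{(\tilde x)_Q},\qquad
\frac{N_\xi(x,t)}{(x)_Q}=\sum(-1)^l\,\frac{S_\xi(\tilde x,t)}{(\tilde x)_Q}.
\]
The sums run over the ordered decompositions $x=x^1+\ldots+x^l$ into non-zero types, and $\tilde x(a)=\sum_ix^i(a+i\varepsilon)$ for small $\varepsilon>0$.
\end{lemma}

\begin{proof}
Let $\cF$ be a graded flag $0=W_0\subsetneq\ldots\subsetneq W_l=\gr L$ with quotients of types $x^i$. There are $(x)_Q/(\tilde x)_Q$ such flags. Take a basis that splits $L$ and is adapted to $\cF$, and lower by $i\varepsilon$ the degrees of the vectors added at the $i$-th step. We obtain a lattice function $L_\cF$ of type $\tilde x$. The quotient $\fb_{L_\cF,-t}/\fb_{L,-t+}$ consists of those $b$ that preserve $\cF$. The image $\tilde b\in\ob_{L_\cF,-t}$ of such $b$ is the direct sum of the maps $b_i$ induced on the shifted modules $W_i/W_{i-1}$. These modules lie in disjoint sets of degrees, so $\mob(\tilde b)=\prod_i\mob(b_i)$.

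By \eqref{eq:sys}, the two formulas now follow from the identities
\[
\mob(b)=\sum_{\cF}(-1)^l,\qquad 1=\sum_{\cF}(-1)^l\prod_i\mob(b_i),
\]
in which $\cF$ runs over the $b$-stable graded flags. These are the geometric series for the inverses of the zeta function and of the M\"obius function in the incidence algebra.
\end{proof}

\begin{lemma}\label{lem:inj}
The map $\cN_{r,Q}$ is injective for every rational $r\geq0$.
\end{lemma}

\begin{proof}
The case $r=0$ was noted above. Let $r>0$ and $\cN_{r,Q}(g)=0$, with $g\in\Lambda_m$, and put $\xi=\xi^g$. By Lemma \ref{lem:mob}, $S_\xi(\cdot,r)=0$. The only nilpotent semisimple $b$ is $0$, so $\xi_{L,r}(0)=0$ for all $L$.

Suppose that $\xi_{L,r}(b)\neq0$, with $\|b\|$ minimal. Let $\cF$ be the flag $W_i=\ker b^i$. Then $0=\xi_{L_\cF,r}(0)$ is the sum of $\xi_{L,r}(b')$ over all $b'$ with $b'W_i\subset W_{i-1}$. Such $b'$ has $\ker (b')^i\supseteq\ker b^i$ for all $i$. So it is isomorphic to $b$, or else $\|b'\|<\|b\|$. The sum is therefore a positive multiple of $\xi_{L,r}(b)$, a contradiction. Thus $\xi$ vanishes at level $r$, and $g=0$ by Lemma \ref{lem:rigid}.
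\end{proof}

\section{Simple characters}\label{sect:simple}

From now on, degrees are measured with the valuation of $F$. If $E/F$ has ramification index $e$ and residual degree $f$, then $Q=q^f$, types over $E$ are functions on $\R/e^{-1}\Z$, and level $t$ means level $et$ in the sense of Sections \ref{sect:dps} and \ref{sect:sys}.

A \emph{datum} $(\beta,\theta)$ consists of an element $\beta$ that generates a field $E$ and defines a simple stratum $[\mathfrak A(E),\cdot,0,\beta]$ in $\End_F(E)$, together with a simple character $\theta$ for this stratum. We also allow $(0,1)$. Every endo-class comes from a datum. Put $r(\beta)=-k_0(\beta,\mathfrak A(E))/e\in e^{-1}\Z_{>0}$, with $r(\beta)=\infty$ if $E=F$.

Let $V$ and $B$ be as before, and let $A=\End_F(V)$. A lattice function $L$ over $E$ also defines a filtration $\fa_{L,t}$ of $A$. For $c\in A$, write $\psi^A_c(1+X)=\psi_F(\tr_{A/F}cX)$. The datum provides groups $H_L\subset J_L\subset1+\fa_{L,0+}$, usually called $H^1$ and $J^1$, and, by transfer, a character $\theta_L$ of $H_L$. Let $H_L^t$ and $J_L^t$ be their intersections with $1+\fa_{L,t}$. If $E=F$, then $H_L=J_L=1+\fa_{L,0+}$, and $\theta_L$ is the restriction of one fixed character of $A^\times$.

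We use the following known facts. The numbers refer to \cite{BK93}, which treats lattice chains. For their extension to lattice sequences, and for (S2), see \cite[\S5]{BK99} and \cite[\S2]{SS08}.

\begin{itemize}
\item[(S1)] Both $H^t_L$ and $J^t_L$ meet $B$ in $U_{L,t}$. The group $J_L$ normalizes $H_L$ and $\theta_L$, the quotient $J_L/H_L$ is abelian, and the pairing $\theta_L([\cdot,\cdot])$ on it is non-degenerate (\S3.1, 3.3.1, 3.4.1). Hence a unique irreducible representation $\eta_L$ of $J_L$ contains $\theta_L$, and $\dim\eta_L=[J_L:H_L]^{1/2}$.

\item[(S2)] These objects are compatible with $E$-linear isomorphisms and are unchanged by translations of $L$. If $L=\bigoplus L^j$ over $E$, then $H_L^t$ has an Iwahori decomposition with Levi part $\prod H^t_{L^j}$. The character $\theta_L$ is $\bigotimes\theta_{L^j}$ on the Levi part and is trivial on the unipotent parts. In particular, any two characters $\theta_L,\theta_{\tL}$ agree on $H_L\cap H_{\tL}$, as one sees with a common splitting basis.

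\item[(S3)] Let $E\neq F$ and $r=r(\beta)$. The next term $\beta'\in\End_F(E)$ of a defining sequence is part of a datum $(\beta',\theta')$, whose objects we mark with a prime. We have $r(\beta')>r$ and $[E':F]<[E:F]$. A basis that splits $L$ identifies $V$ with $E^m$, and thereby makes $L$ a lattice function over $E'$. Then $\beta-\beta'\in\fa_{L,-r}$ and
\[
H_L=U_{L,0+}H_L^{r/2+},\quad H_L^{r/2+}=H_L'^{\,r/2+},\quad J_L=U_{L,0+}J_L^{r/2},\quad J_L^{r/2}=J_L'^{\,r/2}.
\]
On $H_L^{r/2+}$ we have $\theta_L=\theta'_L\psi^A_{\beta-\beta'}$ (2.4.1, 3.1.7--3.1.10, 3.2.1--3.2.5).

\item[(S4)] In (S3), let $V=E$. The restriction of $\psi^A_{\beta-\beta'}$ to $U'_{L,r}$ is $\psi_\zeta$, for an element $\zeta\in B'$ of valuation $-r$ that is minimal over $E'$. The field $E'[\zeta]$ normalizes the lattice chain of $L$, and has ramification index $e$ and residual degree $f$ over $F$ (2.4.1, 2.2.8).

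\item[(S5)] Let $0<t<r=r(\beta)$. Put $\fn=\{z\in\fa_{L,r-t}:[\beta,z]\in\fa_{L,-t}\}$, with $\fn=0$ if $E=F$. Then $[\beta,\fn]=\fa_{L,-t}\cap[\beta,A]$ (1.4.9, 1.4.10). For $z\in\fn$, the element $1+z$ normalizes $H^t_L$, and $\theta_L^{1+z}=\theta_L\psi^A_{[\beta,z]}$ on this group (3.3.9; see also \cite[Lemma 4.5]{SS16}).

\item[(S6)] Suppose further that the set of jumps of $L$ is $N^{-1}\Z$ and contains $t$. Then every element of $A^\times$ that intertwines $\theta_L|_{H_L^{t+}}$ lies in $\Omega B^\times\Omega$, where $\Omega$ is the group generated by $J_L$ and $1+\fn$ (3.3.2).
\end{itemize}

Lattice sequences correspond to rational degrees. By (S2) and (S3), for a fixed basis all the groups and characters above depend only on the face containing $(a_1,\ldots,a_m,t)$ in a locally finite arrangement of rational hyperplanes. So the definitions and the facts extend to real degrees. From \eqref{eq:near} and (S3), by induction on $[E:F]$, we obtain for $t>0$
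\begin{equation}\label{eq:nearH}
H_L^{t+}\subset H_{\tL}^{\tlt+}\subset J_{\tL}^{\tlt}\subset J_L^t\qquad\text{for }(\tL,\tlt)\text{ near }(L,t).
\end{equation}

\subsection{Normalized multiplicities}
Give $A$ and $B$ the additive Haar measures that are self-dual for $\psi_F\circ\tr$ and $\psi_E\circ\tr$. Suppose that the type $x$ of $L$ is invariant under translation by a rational number $r>0$. Then $[\fb_{L,a}:\fb_{L,a+r}]=q^{r\dim_FB}$ for all $a$. Dual lattices have inverse volumes, and $|\ob_{L,0}|=Q^{x\cdot x}$. Hence
\begin{equation}\label{eq:vol}
\vol_B(U_{L,r})=Q^{x\cdot x/2}\,q^{-r\dim_FB},\qquad
\vol_B(U_{L,r/2})\vol_B(U_{L,r/2+})=q^{-r\dim_FB}.
\end{equation}
In the setting of (S3) this applies to both $B$ and $B'$, since $r(\beta)\in e^{-1}\Z$.

Define a constant recursively by $D=1$ if $E=F$, and by
\[
D=D'\,q^{r(\beta)(\dim_FB'-\dim_FB)/2}
\]
otherwise. Fix an irreducible representation $\pi$ of $A^\times$. For an open subgroup $K\subset J_L$ and a character $\vartheta$ of $K$, put
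\[
M(K,\vartheta)=D\,\frac{\vol_A(K)}{\vol_B(K\cap B)}\,\dim\Hom_K(\vartheta,\pi).
\]

\begin{lemma}\label{lem:eta}
We have $M(H_L,\theta_L)=\dim\Hom_{J_L}(\eta_L,\pi)$.
\end{lemma}

\begin{proof}
Let $h=\vol_A(H_L)/\vol_B(U_{L,0+})$ and $j=\vol_A(J_L)/\vol_B(U_{L,0+})$. Since $\dim\eta_L=(j/h)^{1/2}$, we must show that $hj=D^{-2}$. This is clear if $E=F$. Otherwise, let $r=r(\beta)$. By (S3) for both data, and by \eqref{eq:vol},
\[
hj\,q^{-r\dim_FB}=\vol_A(H_L^{r/2+})\vol_A(J_L^{r/2})=h'j'\,q^{-r\dim_FB'}.
\]
The claim follows by induction.
\end{proof}

For $0<t<r(\beta)$ and $b\in\ob_{L,-t}$, extend $\psi_b$ trivially across $H_L^{t+}$, and put
\[
\xi_{L,t}(b)=M(U_{L,t}H_L^{t+},\,\theta_L\psi_b).
\]

\begin{lemma}\label{lem:key}
Let $0<t<r(\beta)$, let $H_L^{t+}\subset K\subset J_L^t$ be a subgroup, and let $\vartheta$ be a character of $K$ that agrees with $\theta_L$ on $H_L^{t+}$. Then $M(K,\vartheta)$ is the sum of $\xi_{L,t}(b)$ over all $b$ for which $\theta_L\psi_b=\vartheta$ on $K\cap B$. In particular, $\xi$ is a multiplicity system on $(0,r(\beta))$.
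\end{lemma}

\begin{proof}
Let $\chi$ be the character of $J_L^t$ on the subspace of $\pi$ on which $H_L^{t+}$ acts by $\theta_L$. We claim that $\chi$ is supported on $U_{L,t}H_L^{t+}$.

First, the pairing of (S1) is non-degenerate on $J^t_L/H^t_L$ for every $t>0$. Indeed, by (S3), this quotient is $J_L/H_L$ if $t\leq r(\beta)/2$. Otherwise it is $J_L'^{\,t}/H_L'^{\,t}$, with the same pairing because $\psi^A_{\beta-\beta'}$ is trivial on $1+\fa_{L,2t}$, and induction applies.

Now let $\chi(h)\neq0$. For $g\in J^t_L$ we have $[g,h]\in H_L^{t+}$, so $\chi(h)=\chi(ghg^{-1})=\theta_L([g,h])\chi(h)$. Hence $h\in H_L^t$. The same computation with $g\in1+\fn$ shows, by (S5), that $\psi^A_c(h)=1$ for all $c\in\fa_{L,-t}\cap[\beta,A]$. Since $[\beta,A]$ is the orthogonal complement of $B$, duality gives $h-1\in B+\fa_{L,t+}$. So $h$ lies in $U_{L,t}(1+\fa_{L,t+})\cap H_L^t=U_{L,t}H_L^{t+}$, as claimed.

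We have $\vol_A(K)\dim\Hom_K(\vartheta,\pi)=\int_K\chi\,\overline\vartheta$. By the claim, $M(K,\vartheta)$ does not change when $K$ is replaced by $(K\cap B)H_L^{t+}$. The ratio of volumes in the definition of $M$ is the same for all groups between $H_L^{t+}$ and $U_{L,t}H_L^{t+}$. The formula follows by decomposing under $U_{L,t}$.

To obtain \eqref{eq:sys}, apply the formula to $K=U_{\tL,\tlt}H_{\tL}^{\tlt+}$ and $\vartheta=\theta_{\tL}\psi_{\tilde b}$. This is permitted by \eqref{eq:nearH} and (S2).
\end{proof}

The next argument is a standard one in the theory of simple characters; compare \cite{SkS}.

\begin{lemma}\label{lem:supp}
Fix $0<t<r(\beta)$. As $L$ varies, all $b$ with $\xi_{L,t}(b)\neq0$ have the same characteristic polynomial over $\gr E$.
\end{lemma}

\begin{proof}
If $t$ is irrational, every $b$ is nilpotent. Let $t$ be rational, and let $\xi_{L_i,t}(b_i)\neq0$ for $i=1,2$. Then $\pi$ contains characters $\vartheta_i=\theta_{L_i}\psi^A_{c_i}$ of $H^t_{L_i}$, where $c_i\in\fa_{L_i,-t}$ and $\psi^A_{c_i}=\psi_{b_i}$ on $U_{L_i,t}$. Since $\pi$ is irreducible, $\vartheta_1$ and $\vartheta_2$ intertwine.

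We may assume that $t$, $e^{-1}$ and all degrees lie in $N^{-1}\Z$. Replace $L_i$ by $\bigoplus_{j=1}^NL_i(\cdot+j/N)$ on $V^N$, and let $c_i$ and $b_i$ act diagonally. By (S2) the resulting characters still intertwine, and the characteristic polynomials are raised to the power $N$. The two lattice functions now have the same type. So we may assume that $L_1=L_2=L$, with $L$ as in (S6).

An element that intertwines $\vartheta_1$ with $\vartheta_2$ lies in $\Omega g\Omega$ for some $g\in B^\times$. By (S1) and (S5), conjugation by $\Omega$ preserves $H^t_L$ and does not change the restriction of $\vartheta_i$ to $U_{L,t}$. By (S2), $g$ intertwines $\theta_L$. So $g$ intertwines $\psi_{b_1}$ with $\psi_{b_2}$. By duality, the coset $b_1$ meets a conjugate of the coset $b_2$, say in $X$. Both characteristic polynomials are then obtained from that of $X$, by projecting its $j$-th coefficient to the component of $\gr E$ of degree $-jt$.
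\end{proof}

\subsection{Crossing a jump}
Suppose that $\pi$ contains $\theta_L|_{H_L^{t_0+}}$, for some $L$ and some $0\leq t_0<r(\beta)$. By Lemma \ref{lem:supp}, the system $\xi$ is nilpotent on $(t_0,r(\beta))$. By Lemma \ref{lem:rigid}, it equals $\xi^g$ there, for a unique $g\in\Lambda_m$. We call $g$ the \emph{germ} of $\pi$ at $(\beta,\theta)$.

If $E=F$, then $\xi$ is the system of a twist of $\pi$ by a character. For large $t$ it agrees with $\xi^{\bc(\pi)}$, by \eqref{eq:lce}. So in this case the germ is $\bc(\pi)$.

If $E\neq F$ and $r=r(\beta)$, then by (S3) $\pi$ contains $\theta'_L|_{H_L'^{\,r+}}$. So $\pi$ also has a germ $g'$ at $(\beta',\theta')$, and $\xi'=\xi^{g'}$ on $(r,r(\beta'))$. The basis used in (S3) plays no role here, since all embeddings of $E'$ in $A$ are conjugate.

\begin{proposition}\label{prop:jump}
We have $g'=\varphi_{e'r,Q'}\circ\Psi_{f/f'}\circ\varphi_{er,Q}^{-1}\,(g)$.
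\end{proposition}

\begin{proof}
We compare $\xi'$ and $\xi^g$ at the level $r$ itself.

Let $\zeta$ be as in (S4). Its minimality means that $e'r$ has exact denominator $e/e'$, and that the graded field $\mathbb K=\gr E'[\zeta]$ of $E'[\zeta]$ is generated over $\gr E'$ by the image of $\zeta$. Let $\phi$ be the minimal polynomial of this image. The non-zero components of $\mathbb K$ have size $Q$ and are indexed by $e^{-1}\Z$. So graded $\mathbb K$-modules are classified by the types $x$ over $E$. The module of type $x$ has type $x'=(f/f')\,x$ over $E'$, both being viewed as functions on $\R$. Call the types $x'$ that arise in this way \emph{special}.

Let $L$ be a lattice function over $E$ of type $x$, and let $b_L\in\ob{}'_{L,-r}$ represent the restriction of $\psi^A_{\beta-\beta'}$ to $U'_{L,r}$. By (S4), the pair $(\gr L,b_L)$ is the $\mathbb K$-module of type $x$. Put $K=H^r_L=H_L'^{\,r}$. Lemma \ref{lem:key} and \eqref{eq:sides} give
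\[
M'(K,\theta_L)=\xi'_{L,r}(b_L),\qquad M(K,\theta_L)=N_\xi(x,r-\varepsilon)=\xi^g_{L,r}(0).
\]
These are two normalizations of the same multiplicity. By \eqref{eq:vol} and the definition of $D$,
\begin{equation}\label{eq:cross}
Q'^{\,x'\cdot x'/2}\,q^{-r\dim_FB'/2}\,\xi'_{L,r}(b_L)=Q^{x\cdot x/2}\,q^{-r\dim_FB/2}\,\xi^g_{L,r}(0).
\end{equation}

By assumption, $\xi'_{L,r}(b_L)\neq0$ for some $L$. By Lemma \ref{lem:supp}, every $b$ in the support of $\xi'$ at level $r$ has a power of $\phi$ as its characteristic polynomial. Such a $b$ is semisimple exactly when $\phi(b)=0$, that is, when it defines a $\mathbb K$-module. So $S_{\xi'}(\cdot,r)$ vanishes on types that are not special. For a special type $x'$, with $m'=|x'|$, these $b$ form the orbit of $b_L$. Its size is the ratio of the orders of the two automorphism groups,
\[
\frac{(x')_{Q'}\,Q'^{\,(x'\cdot x'-m')/2}}{(x)_Q\,Q^{(x\cdot x-m)/2}}.
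\]
By \eqref{eq:mob}, $\mob(b_L)=(-1)^mQ^{(x\cdot x-m)/2}$. This is also the value of $\mob(0)$ over $E$, and only $b=0$ contributes to $S_{\xi^g}(x,r)$. Multiplying \eqref{eq:cross} by $(-1)^m/(x)_Q$, we therefore obtain
\[
Q'^{\,m'/2}\,q^{-r\dim_FB'/2}\,\frac{S_{\xi'}(x',r)}{(x')_{Q'}}=Q^{m/2}\,q^{-r\dim_FB/2}\,\frac{S_{\xi^g}(x,r)}{(x)_Q}.
\]

Now apply the second formula of Lemma \ref{lem:mob} to both systems. For small $\varepsilon$, a shifted sum of types over $E'$ is special if and only if each summand is special. Hence the last identity remains true with $N$ in place of $S$, and $N_{\xi'}(\cdot,r)$ vanishes on types that are not special. By \eqref{eq:sides}, $N_{\xi'}(\cdot,r)=N_{g'}(\cdot,r)$.

Since $q^{r\dim_FB}=Q^{erm^2}$, and similarly for $B'$, this says that $\cN_{e'r,Q'}(g')$ is obtained from $\cN_{er,Q}(g)$ by the substitution $\bar y_a\mapsto\bar y_a^{\,f/f'}$, $a\in\R/e^{-1}\Z$. By Proposition \ref{prop:slope}, $\cN_{er,Q}(g)=(\varphi_{er,Q}^{-1}g)(\bar y)$. By the same proposition, the two sides of the asserted formula have the same image under $\cN_{e'r,Q'}$. Lemma \ref{lem:inj} ends the proof.
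\end{proof}

\section{Explicit expansions}\label{sect:explicit}

Let $(\beta,\theta)$ be a datum for an endo-class $\Theta$ of degree $\delta$. It remains to find the germ of a $\Theta$-pure representation at $(\beta,\theta)$.

Let $\rho$ be a supercuspidal representation of $G_{u\delta}$ of endo-class $\Theta$. Let $\St(\rho,k)$ and $Z(\rho,k)$ be the generic and the Zelevinsky representation of the segment $[0,k)$. As $\rho$ and $k$ vary, the classes of the $\St(\rho,k)$ generate the Grothendieck ring of $\Theta$-pure representations \cite{Zel}.

The series $\sum_\alpha d_{\delta\alpha}(\pi)y^\alpha$, taken over compositions with zero parts allowed, is multiplicative on this ring. This follows from the geometric lemma and the multiplicativity of $\dim\Wh$. By the description of Jacquet modules in \cite[3.4, 9.5]{Zel}, the series equals $\Psi_u(\sh_k)$ for $\St(\rho,k)$ and $\Psi_u(\se_k)$ for $Z(\rho,k)$. So it is always symmetric, $\bd_\delta$ is a ring homomorphism, and
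\begin{equation}\label{eq:segments}
\bd_\delta(\St(\rho,k))=\omega\Psi_u(\sh_k),\qquad\bd_\delta(Z(\rho,k))=\omega\Psi_u\omega(\sh_k).
\end{equation}
The same holds for $\bd_1$ on the full Grothendieck ring, with $u\delta$ in place of $u$.

Let $L_0$ be a lattice function with all degrees $0$, and let $\kappa$ be a $\beta$-extension of $\eta_{L_0}$. The exact functor $\bK(\pi)=\Hom_{J_{L_0}}(\kappa,\pi)$ takes values in representations of $GL_m(k_E)$. Another choice of $\kappa$ twists it by a character. We use two known facts.

\begin{itemize}
\item[(K1)] If $L$ is a lattice chain refining $L_0$, with block sizes $\alpha$, then $\dim\Hom_{J_L}(\eta_L,\pi)=\dim\bK(\pi)^{N_\alpha(k_E)}$. This is \cite[(5.2.5)]{BK93} combined with Frobenius reciprocity.

\item[(K2)] The functor $\bK$ is non-zero on irreducible $\Theta$-pure representations, and it commutes with parabolic induction for compatible choices of $\kappa$. The representation $\sigma=\bK(\rho)$ is irreducible and cuspidal, and $\bK(\St(\rho,k))$ is, up to a twist, the generic constituent of $\sigma^{\times k}$. See \cite[\S\S5--6]{SZ} and \cite[\S5]{MS}.
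\end{itemize}

\begin{lemma}\label{lem:bottom}
The germ at $(\beta,\theta)$ of an irreducible $\Theta$-pure representation $\pi$ of $G_{m\delta}$ is $\bd_\delta(\pi)$.
\end{lemma}

\begin{proof}
By (K2), $\pi$ contains $\theta_{L_0}$. So the germ $g$ is defined, and $\xi=\xi^g$ on $(0,r(\beta))$. Lemmas \ref{lem:eta} and \ref{lem:key} give
\[
N_g(x,0)=N_\xi(x,\varepsilon)=M(H_L,\theta_L)=\dim\Hom_{J_L}(\eta_L,\pi).
\]
The left side depends only on the list $\alpha(x)$ of non-zero values of $x$. Let $\cN$ be the injective ring homomorphism that equals $Q^{-m/2}\cN_{0,Q}$ on $\Lambda_m$. By (K1),
\[
\cN(g)=\mathcal K(\pi):=\sum_{|x|=m}\dim\bK(\pi)^{N_{\alpha(x)}(k_E)}\,\frac{y^x}{(x)_Q}.
\]
By (K2) and the Mackey formula, $\mathcal K$ is a ring homomorphism. So it suffices to check that $\mathcal K=\cN\circ\bd_\delta$ on the representations $\St(\rho,k)$.

The generic constituent of $\sigma^{\times k}$ has dimension $Q^{uk(k-1)/2}(uk)_Q/(k)_{Q^u}$ \cite[IV.6]{Mac}. Its Harish-Chandra restriction of type $\alpha$ vanishes unless $u$ divides all parts of $\alpha$, and is then a tensor product of representations of the same kind. Recall Euler's identities
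\[
\sum_k\frac{Q^{k(k-1)/2}z^k}{(k)_Q}=\exp\sum_{j\geq1}\frac{z^j}{j(Q^j-1)},\qquad
\sum_k\frac{z^k}{(k)_Q}=\exp\sum_{j\geq1}\frac{(-1)^{j-1}z^j}{j(Q^j-1)}.
\]
The first one, with $Q^u$ in place of $Q$, gives
\[
\sum_k\mathcal K(\St(\rho,k))=\exp\sum_{j\geq1}\frac{\mathsf p_{uj}(\bar y)}{j(Q^{uj}-1)}.
\]
Since $\sum_k\cN(\sh_k)=\sum_xy^x/(x)_Q$, the second one gives $\cN(\omega\mathsf p_j)=\mathsf p_j(\bar y)/(Q^j-1)$. So the displayed series equals $\sum_k\cN(\omega\Psi_u\sh_k)$, and \eqref{eq:segments} ends the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Since $\bc$ is multiplicative, we may assume that $\pi$ is $\Theta$-pure. By (S3), the defining sequence extends to data $(\beta_i,\theta_i)$. By Lemma \ref{lem:bottom} and the discussion before Proposition \ref{prop:jump}, $\pi$ has a germ $g_i$ at each of them, and $g_0=\bd_\delta(\pi)$. Proposition \ref{prop:jump} gives $g_i=T_i(g_{i-1})$. Finally $g_s=\bc(\pi)$, because $\beta_s\in F$.
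\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:kl}]
By Theorem \ref{thm:main} and \eqref{eq:segments}, $\bc(Z_\rho([a,b)))=\Phi_\rho(\sh_{b-a})$. As in \cite{G24}, we now use the identity \cite[Corollary 10.1]{LM}
\begin{equation}\label{eq:kl}
[Z_\rho(\m)]=\sum_{\sigma\in S_k}\sgn(\sigma w)\,P_{w_0\sigma,\,w_0w}(1)\prod_{i=1}^k\bigl[Z_\rho([a_i,b_{\sigma(i)}))\bigr]
\end{equation}
in the Grothendieck ring, in which a segment of length $0$ contributes $1$ and a segment of negative length contributes $0$. Applying the ring homomorphism $\bc$ gives the theorem.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:sharp}]
If all the $\Theta_j$ have degree $1$, then $\bc(\pi)=\prod_j\bd_1(\pi_j)=\bd_1(\pi)$.

Suppose that $\deg\Theta_1>1$, and let $r>0$ be its last jump. Then $\bc(\pi_1)=\varphi_{r,q}\Psi_f(g)$, where $g$ is homogeneous of positive degree, $r$ has exact denominator $e$, and $ef>1$. By Proposition \ref{prop:slope}, every type that occurs in $\cN_{r,q}(\bc(\pi))$ is at least $f$ on a whole coset of $e^{-1}\Z$. Let $L$ be the lattice function on $F^n$ given by the standard basis with small, pairwise distinct degrees. Its type $x$ is not of this kind, so $N_{\bc(\pi)}(x,r)=0$.

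Write $\pi$ as a product of representations $Z_\rho(\m)$, and replace each $\rho$ by a depth-zero supercuspidal representation of the same group. We obtain a non-zero representation $\pi^0$ whose constituents have depth zero. By \eqref{eq:segments}, \eqref{eq:kl} and the first case, $\bd_1(\pi)=\bd_1(\pi^0)=\bc(\pi^0)$. Applying Section \ref{sect:simple} to the datum $(0,1)$, we see that the system of $\pi^0$ is $\xi^{\bc(\pi^0)}$ on all of $(0,\infty)$. Hence
\[
N_{\bd_1(\pi)}(x,r)=\dim(\pi^0)^{U_{L,r+}}>0,
\]
because $U_{L,r+}\subset1+M_n(\mathfrak p_F)$. Thus $\bc(\pi)\neq\bd_1(\pi)$.
\end{proof}

\begin{example}
Let $\rho$ be a supercuspidal representation of $G_n$, $n>1$, of depth $d/n$ with $\gcd(d,n)=1$. Then $s=1$, $e_0=n$ and $r_1=d/n$. Solving \eqref{eq:newton} gives
\[
\bc(\rho)=q^{(n-1)(d-1)/2}\sum_\alpha(-1)^{n-l}\,\frac{q^{\alpha_1}-1}{q-1}\;q^{-\sum_{i\geq2}\alpha_i\lfloor d(\alpha_1+\ldots+\alpha_{i-1})/n\rfloor}\;\sh_\alpha,
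\]
where $\alpha=(\alpha_1,\ldots,\alpha_l)$ runs over the compositions of $n$.

For an example with two jumps, take $n=4$, $(e_0,e_1,e_2)=(4,2,1)$ and $(r_1,r_2)=(\frac14,\frac12)$. For every $p$, including $p=2$, we get
\[
\bc(\rho)=\sh_1^4-2(q+1)\sh_2\sh_1^2+q(q+1)\sh_2^2+(q+1)^2\sh_3\sh_1-q(q+1)(q^2+1)\sh_4.
\]
\end{example}

\begin{remark}
The Jacquet-Langlands transfer maps the Grothendieck group of $G_n$ onto that of any inner form, and its effect on the expansion is given in \cite[Theorem 1.7]{HV}. So our formulas also determine the expansions for inner forms, in terms of preimages under this transfer.
\end{remark}

\section{Homogeneity}

The following proof is the descent argument of \cite{W95,DeB}. Graded Jordan bases replace $\mathfrak{sl}_2$-triples, and Lemma \ref{lem:rigid} supplies the base case.

\begin{proof}[Proof of Theorem \ref{thm:hmp}]
We use the datum $(0,1)$, so that $B=A=M_n(F)$. The representation $\pi$ has non-zero vectors fixed by some $U_{L,\varrho+}$. As explained before Proposition \ref{prop:jump}, its system therefore equals $\xi^{\bc(\pi)}$ on $(\varrho,\infty)$.

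Let $\Pi=\pi-\sum_\mu c_\mu(\pi)I_{\mu^t}$, and fix $t>\varrho$. For $Z\in A$, put
\[
\tau(L,Z)=\vol_A(U_{L,t})^{-1}\,\tr\Pi\bigl(\psi^A_{-Z}\cdot1_{U_{L,t}}\bigr).
\]
By Fourier inversion, it suffices to show that $\tau=0$. The number $\tau(L,Z)$ depends only on the coset $Z+\fa_{L,-t+}$, and it is invariant under conjugation. It is also additive: for $\tL$ near $L$, the value on a coset of $\fa_{\tL,-t+}$ is the sum of the values on the cosets of $\fa_{L,-t+}$ inside it.

Let $\Sigma$ be the set of pairs $(L,s)$, $s\geq t$, such that $\tau(L,Z)\neq0$ for some $Z\in\fa_{L,-s}$. Up to conjugation, $L$ is given by the standard basis with degrees in $[0,1]$. By additivity and \eqref{eq:near}, such pairs in $\Sigma$ form a closed subset of $[0,1]^n\times[t,\infty)$. So if $\tau\neq0$, there is $(L,s)\in\Sigma$ with $s$ minimal. Let $Z$ be a corresponding element. Since the system of $\Pi$ vanishes at level $t$, we have $s>t$.

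Under translation by $U_{L,s}$, the function $\psi^A_{-Z}1_{U_{L,t}}$ transforms by the character $\psi^A_{-Z}$. Hence $\psi^A_Z|_{U_{L,s}}$ occurs in $\pi$ or in some $I_\lambda$, and the image $\bar Z$ of $Z$ in $\fa_{L,-s}/\fa_{L,-s+}$ is nilpotent.

Choose a homogeneous Jordan basis for $\bar Z$. Give the vectors of each block of size $k$ the weights $1-k,3-k,\ldots,k-1$, so that $\bar Z$ has weight $2$. An endomorphism that commutes with $\bar Z$ sends the first vector of such a block into $\ker\bar Z^k$, where all weights are at least $1-k$. So the centralizer of $\bar Z$ lies in non-negative weights. By duality for the trace form, every endomorphism of $\gr L$ of positive weight is a commutator with $\bar Z$. This holds in every characteristic.

Lift the basis to $F^n$, and define $\tL$ by adding to each degree $\varepsilon$ times the weight. Then $\fa_{\tL,-t+}/\fa_{L,-t+}$ is the part of positive weight in $\fa_{L,-t}/\fa_{L,-t+}$. Each of its elements is therefore represented by $[Y,Z]$, for some $Y\in\fa_{L,s-t}$. Since $s>t$, we have
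\[
(1+Y)Z(1+Y)^{-1}\equiv Z+[Y,Z]\pmod{\fa_{L,-t+}}.
\]
So all cosets of $\fa_{L,-t+}$ in $Z+\fa_{\tL,-t+}$ are conjugate, and $\tau(\tL,Z)$ is a positive multiple of $\tau(L,Z)$. But $Z\in\fa_{\tL,-s+}$, which contradicts the minimality of $s$.
\end{proof}

\end{document}
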